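\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Dolbeault Langlands for surfaces]{A proof of Dolbeault geometric Langlands for surfaces of Picard number one and for twisted Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hilb}{Hilb}
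\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\CT}{CT}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xs}{\mathcal{X}^{\mathrm{ss}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bS}{\overline{S}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} #2.\par\smallskip}

\begin{document}

\begin{abstract}
The Dolbeault geometric Langlands conjecture of P\u{a}durariu--Toda, extended by Toda to surfaces with nef anticanonical class, identifies coherent sheaves on a stack of semistable one-dimensional sheaves with the limit category of the stack of all pure ones. We prove this equivalence over the whole base, for every curve class, Euler characteristic and weight, on the following surfaces: the projective plane, K3 and abelian surfaces of Picard number one, and the total space of a line bundle $L$ of positive degree on a curve of genus $g$, with $L$ canonical or $\deg L>2g-2$. Non-reduced curves and strictly semistable sheaves are included. The proof does not extend the Arinkin sheaf. It embeds both sides into a Whittaker category built from Hilbert schemes of points.
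\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}
Let $S$ be a smooth quasi-projective surface and $\beta\neq0$ an effective class of compact curves. Let
\[
\M(\beta,\chi)\to\rB
\]
be the derived stack of compactly supported pure one-dimensional sheaves of class $\beta$ and Euler characteristic $\chi$, with its map to the derived scheme of curves of class $\beta$. When $S$ is the cotangent bundle of a curve, this is the Hitchin fibration for $\GL_n$. When $S$ is a K3 surface, it is the Beauville--Mukai system.

The stack $\M(\beta,\chi)$ is usually not quasi-compact. Its \emph{limit category} $\IndL(\M(\beta,\chi))_w$ is a category of ind-coherent sheaves of central weight $w$, cut out by bounds on $\Gm$-weights \cite{PT,To3}. For an integer $a$ put $a_\beta=a+\frac12\beta(K_S+\beta)$.

\begin{conj}[\cite{PT} for Higgs bundles, {\cite[Conjecture 1.1]{To4}}]\label{conj}
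If $-K_S$ is nef, there is a $\rB$-linear equivalence
\[
\IndCoh(\M(\beta,w)^{\mathrm{ss}})_{-\chi_\beta}\simeq\IndL(\M(\beta,\chi))_{w_\beta}.
\]
\end{conj}

Toda \cite{To1} proved the version with nilpotent singular supports for $\GL_2$-Higgs bundles with reduced spectral curves. We remove the conditions on the rank and on the curves, and we allow other surfaces.

\begin{thm}\label{main}
Conjecture~\ref{conj} holds over the whole of $\rB$, for all $\beta$, $\chi$ and $w$, in the following cases, where $\Sigma$ is a smooth projective curve of genus $g$.
\begin{enumerate}
\item[(a)] $S=\mathbb P^2$, or $S=\Tot_\Sigma(L)$ with $\deg L>\max\{0,2g-2\}$.
\item[(b)] $S$ is a K3 or abelian surface of Picard number one, or $S=\Tot_\Sigma(\Omega_\Sigma)$ with $g\geq2$.
\end{enumerate}
\end{thm}

This list contains every projective surface of Picard number one with $-K_S$ nef. The last case gives the conjecture in the form stated in \cite{To1}.

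\begin{cor}\label{cor:higgs}
For $g\geq 2$ and all $n,\chi,w$, there is a $\rB$-linear equivalence
\[
\IndCoh_{\mathcal N}(\mathrm{Higgs}_{\GL_n}(w)^{\mathrm{ss}})_{-\chi}\simeq\IndL_{\mathcal N}(\mathrm{Higgs}_{\GL_n}(\chi))_w .
\]
\end{cor}

Write $\mathbb T(\beta,\chi)_w$ for the quasi-BPS category, that is, the limit category of the semistable locus.

\begin{cor}\label{cor:bps}
Let $S$ be as in Theorem~\ref{main} and let $(\beta,w)$ be primitive. For every $\chi$,
\[
\mathbb T(\beta,\chi)_{w_\beta}\simeq\Coh(\M(\beta,w)^{\mathrm{ss}})_{-\chi_\beta}.
\]
\end{cor}

For a K3 surface the left side may live on a singular moduli space which has no symplectic resolution. Up to a trivial derived structure, the right side is a twisted derived category of a smooth symplectic variety.

\subsection{Summary of the ingredients}
\leavevmode

\noindent\textbf{(i) A Whittaker functor.} We pull back to the space of pairs $Z\subset C$, push forward to $\Hilb^d$, and apply the McKay correspondence. Hecke operators become restriction functors for symmetric groups.

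\noindent\textbf{(ii) The torsion stratification.} The Hilbert scheme is open in the stack of all rank one sheaves. The weight bounds of the limit category are exactly those needed to extend morphisms across the complement.

\noindent\textbf{(iii) Tannaka duality.} A vanishing theorem shows that the Whittaker functor takes values in quasi-coherent sheaves on a stack of one-dimensional sheaves.

\noindent\textbf{(iv) Two arguments for symplectic surfaces.} Coherence is obtained by adding an auxiliary curve. Essential surjectivity is obtained from a density theorem for semisimple endomorphisms.

\subsection{History}
The classical limit of geometric Langlands duality was proposed by Donagi--Pantev \cite{DP}. Arinkin \cite{Ar} treated integral planar curves, and Melo--Rapagnetta--Viviani \cite{MRV} treated fine compactified Jacobians of reduced ones. Li \cite{Li} extended the kernel to non-reduced curves for twisted Higgs bundles of rank two. Limit categories were introduced in \cite{PT}. After \cite{To1}, Toda treated spectral curves with type $A$ singularities in every rank \cite{To2}, and developed the theory for surfaces \cite{To3,To4}. A proof by P\u{a}durariu--Toda for rank two and $\deg L>2g$ is announced in \cite{To4}.

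Several of our ideas have de Rham ancestors. Embedding both sides into a Whittaker category is the strategy of \cite{Ga}. Theorem~\ref{ff} is an analogue of Beraldo's theorem \cite{Be}, and Proposition~\ref{vanish} of the vanishing conjecture of \cite{FGV}. The proof of Proposition~\ref{coh} is modelled on Rankin--Selberg unfolding \cite{Ly}. The degeneration in Lemma~\ref{dense} follows a method of Aizenbud--Avni \cite{AA}.

\subsection{Outline of the proof}
Write $\Xs=\M(\beta,w)^{\mathrm{ss}}$. In Section~\ref{sec:wh} we construct a functor $\bL$ from the limit category to $\QCoh(\X)$, for a bounded stack $\X\supset\Xs$. It takes Hecke operators to Wilson operators. In Section~\ref{sec:ff} we show that $\bL$ is fully faithful on compact objects. In Section~\ref{sec:norm} we show that its image lives on $\Xs$, and we finish case (a). Section~\ref{sec:symp} finishes case (b) and proves linearity over $\rB$. Four lemmas are proved in Section~\ref{sec:lem}.

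\subsection{Toward the general conjecture}
We do not prove Conjecture~\ref{conj} for all surfaces with $-K_S$ nef. The main obstruction is that Sections~\ref{sec:norm} and~\ref{sec:symp} deform every semistable sheaf to a line bundle on a moving smooth curve. This can fail if $S$ contains a curve $C$ with $C^2\leq0$. It is also expected \cite[Conjecture 1.3]{To4} that the equivalence matches quasi-BPS categories. We obtain this only in the situation of Corollary~\ref{cor:bps}.

\subsection{Notation and conventions}
The ground field $k$ is algebraically closed of characteristic zero. Stacks, fibre products and functors, including $\Hom$ and $\Gamma$, are derived. Individual cohomology groups are written $\Ext^i$ and $H^i$. We write $\Gamma_Z$ for local cohomology along $Z$, and $\mathbb D$ for the derived dual.

\section{Preliminary}

\subsection{Moduli stacks}\label{sub:mod}
From now on $S$ is as in Theorem~\ref{main}, and $K=K_S$. Let $\bS$ be $S$ if $S$ is projective, and the projective completion of the line bundle otherwise. The classes of compact curves in $S$ are the multiples of one class $h$ with $h^2>0$. We have $Kh<0$ in case (a), while $K$ is trivial in case (b).

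Put $\M=\coprod_\chi\M(\beta,\chi)$. This stack is quasi-smooth with tangent complex $\Hom(F,F)[1]$. If $C\in\rB$ is the support of $F$, then $\cL_F:=\det(F)^{-1}=\cO(-C)$, and the degree of $F$ on $C$ is $\chi_\beta$. We use three facts.

\begin{enumerate}
\item[(M1)] In each irreducible component of $\M(\beta,\chi)^{\mathrm{ss}}$, the general point is a line bundle on a smooth connected curve, and these curves move. See \cite{LP} for $\mathbb P^2$, \cite{KLS} for K3 and abelian surfaces, and \cite{CL,MS}, \cite[Theorem 2.1]{To1} for Higgs bundles.
\item[(M2)] Every $\cO_C$ is stable, because $\chi(\cO_C)/n=-(nh^2+Kh)/2$ decreases with $n$ for $C$ of class $nh$.
\item[(M3)] In case (a) the semistable stacks are smooth. In case (b) write $h^2=2g-2$. Then their classical truncations are \'etale locally, over the good moduli spaces, stacks of modules over the preprojective algebra of an Ext-quiver \cite{Da,HL}. The same quivers occur for the preprojective algebra of the quiver with one vertex and $g$ loops.
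\end{enumerate}

Choose a smooth curve $D\subset\bS$ in a high multiple of an ample class, and put $r=D\beta$. For a high multiple, no curve $C$ with $DC\leq r$ contains $D$, and $C\mapsto C\cap D$ embeds the classical scheme of curves with $DC=r$ into $\Sym^rD$. Let $\rB'\subset\Sym^rD$ be an open subset whose preimage is $\rB$. Thus $\rB\to\rB'$ is a closed immersion. Slopes are defined by $\mu(F)=\chi(F)/D[F]$.

The involution $F\mapsto\mathcal Ext^1(F,\cL_F)$ of $\M$ over $\rB$ changes the signs of the degree and of the central weight. It therefore suffices to fix $w$, put
\[
\Xs=\M(\beta,w)^{\mathrm{ss}},\qquad \mu=w/r,
\]
and compare $\IndL(\M(\beta,\chi))_{-w_\beta}$ with $\IndCoh(\Xs)_{\chi_\beta}$. We treat all $\chi$ together.

\subsection{Limit categories}
A graded point $\nu\colon B\Gm\to\mathcal Y$ of a quasi-smooth stack extends to a quasi-smooth map $V[-1]/\Gm\to\mathcal Y$. The \emph{regularized fibre} of a coherent complex $A$ is its pull-back along this map, viewed as a complex of $\Gm$-representations. Equivalently, it is the fibre of $A$ on a smooth ambient chart in which $\mathcal Y$ is cut out by a section of $V$. Put
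\[
m^+(A,\nu)=\max\mathrm{wt}-c_1((V^\vee)^{>0}),\qquad
m^-(A,\nu)=\min\mathrm{wt}-c_1((V^\vee)^{<0}),
\]
where $\mathrm{wt}$ is the set of weights of this fibre and $c_1$ is the sum of the weights. These numbers do not depend on $V$ and are unchanged by quasi-smooth pull-back. We have $m^\pm(\mathbb DA)=-m^\mp(A)$. Push-forward along a quasi-smooth closed immersion adds the positive weights of the conormal bundle to $m^+$, and the negative ones to $m^-$.

Put
\[
t(\gamma)=-\mu D\gamma-\tfrac12\gamma(K+\gamma).
\]
For a quasi-compact open $U\subset\M$, the category $\LL(U)\subset\Coh(U)$ consists of the $A$ such that
\begin{equation}\label{window}
t(\gamma)-\gamma(\beta-\gamma)\leq m^-(A,\nu),\qquad m^+(A,\nu)\leq t(\gamma)
\end{equation}
whenever $F'\oplus F''\in U$, $[F'']=\gamma$, and $\nu$ scales $F''$ with weight one. For $F'=0$ this says that the central weight is $t(\beta)=-w_\beta$. In \cite{PT,To4} a bound is imposed for every graded point. This is equivalent, since any cocharacter is a sum of a central one and two-step ones in its Weyl chamber. We write
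\[
\IndL=\lim_U\Ind\LL(U),\qquad \LL=\IndL^{\mathrm{cp}}.
\]

Consider the stack of sequences $0\to F\to F_1\to\cO_x\to0$ with $x\in S$. For $R\in\Perf(\bS)$, the \emph{Hecke operator} $\mathrm H_R$ pulls back along $F$, tensors with $R_x$, and pushes forward along $F_1$.

\begin{thm}[{\cite{PT}, \cite[Theorem 4.24]{To3}, \cite[Theorems 1.2 and 1.4]{To4}}]\label{toda}
The category $\IndL$ is compactly generated, and Hecke operators preserve $\LL$. There is a semiorthogonal decomposition of $\LL$ indexed by the Harder--Narasimhan strata. If $\sigma$ is the inclusion of a stratum and $q$ is the map to its center, the summand is the image under $j_!\sigma_*q^*$ of the limit category of the center. Here $j_!$ is the fully faithful left adjoint of restriction to an open union of strata in which the given one is closed.
\end{thm}

The limit categories of the centers are semiorthogonal summands of $\Coh$ \cite{BPT}. Hence the formation of $\LL$ commutes with extension of $k$, and so do all the constructions below.

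\subsection{Weights along $\Theta$-strata}
Let $\cS$ be a $\Theta$-stratum, with center $\cZ$, in a quasi-compact quasi-smooth stack $\mathcal Y$ with affine diagonal. We normalize its cocharacter so that the normal complex is $\mathbb T_{\mathcal Y}^{<0}$, and put $\eta=-c_1(\mathbb T_{\mathcal Y}^{<0})$.

\begin{thm}[{\cite[Proposition 2.1.3 and Section 3]{HL}}]\label{hl}
Let $a\in\mathbb Z$, and let $Y\in\Coh(\mathcal Y)$ satisfy $m^+(Y)<a+\eta$ along $\cZ$.
\begin{enumerate}
\item If $X$ is perfect with weights $\geq a$ along $\cZ$, then $\Hom(X,\Gamma_\cS Y)=0$.
\item Suppose that $\mathcal H^1(\mathbb T_{\mathcal Y})$ has no positive weights at the points of $\cZ$. Then there is a semiorthogonal decomposition $\Coh(\mathcal Y)=\langle\Coh_\cS^{<a},\Coh^{\geq a}\rangle$, where $\Coh^{\geq a}$ is defined by $m^-\geq a$ along $\cZ$. Moreover $\Gamma_\cS Y\in\Ind\Coh_\cS^{<a}$.
\end{enumerate}
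\end{thm}

The hypothesis of (2) holds for Harder--Narasimhan strata, because $-K$ is nef.

We also need a constant term for an arbitrary component $\cZ$ of the stack of graded points of $\M$. Let $\lambda$ be its cocharacter, and $\eta=-c_1(\mathbb T^{<0})$. Let $\sigma$ and $q$ be the maps from the corresponding stack of filtrations to $\M$ and to $\cZ$.

\begin{lemma}\label{ct}
Suppose that $A$ is coherent and $m^+(A,\lambda)\leq a$ along $\cZ$. Then $q_*\sigma^!A$ has $\lambda$-weights at most $a-\eta$. Its part $\CT(A)$ of weight $a-\eta$ is coherent, and is non-zero exactly where $m^+(A,\lambda)=a$. If $\nu$ lies in a common closed Weyl chamber with $\lambda$, then
\[
m^+(\CT(A),\nu)\leq m^+(A,\nu)+\langle\det\mathbb T^{<0},\nu\rangle .
\]
Where $\CT(A)\neq0$, equality holds for $\nu=n\lambda+\nu'$ with $\nu'$ arbitrary and $n\gg0$.
\end{lemma}

\subsection{Hilbert schemes and the Arinkin sheaf}
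Let $\Hilb^d=\Hilb^d(\bS)$. Let $\rho\colon X^d\to\Hilb^d$ and $\pi\colon X^d\to\bS^d$ be the projections from the isospectral Hilbert scheme. By \cite{BKR,Ha}, $\rho$ is finite and flat, and
\[
\Psi=\pi_*\rho^*\colon\QCoh(\Hilb^d)\to\W_d:=\QCoh(\bS^d/\mathfrak S_d)
\]
is an equivalence. The invariant and anti-invariant parts of $\rho_*\cO$ are $\cO$ and $\det\Gamma(\cO_Z)$.

Let $E$ be a pure sheaf with support $C$. Then $\Psi^{-1}(E^{\boxtimes d})$ is a maximal Cohen--Macaulay sheaf on $\Hilb^d(C)$. If $C$ is reduced, it descends along $Z\mapsto I_{Z/C}$, over any quasi-compact open set and for $d\gg0$, to the \emph{Arinkin sheaf} $\cP_E$ on the fibre of $\M$ over $C$. These sheaves form a symmetric maximal Cohen--Macaulay sheaf $\cP$ on the square of that fibre, flat over both factors. If $E$ is a line bundle, then $\cP_E$ is the line bundle with fibre
\[
\det\Gamma(E\otimes F)^{-1}\otimes\det\Gamma(E)\otimes\det\Gamma(F)\otimes\det\Gamma(\cO_C)^{-1}
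\]
at $F$. Line bundles are dense in the fibre. For all this see \cite{Ar}, \cite[Section 4]{MRV}, \cite[Section 3]{Li} and \cite[Section 2.8]{To1}.

\begin{lemma}\label{arinkin}
Let $E$ have reduced support $C\in\rB$, and $\chi(E)=w$.
\begin{enumerate}
\item If $E$ is a line bundle, then $\cP_E$ satisfies \eqref{window} if and only if $E$ is semistable.
\item If $E$ is semistable, then $\cP_E\in\IndL$.
\item If $E$ is polystable and is a sum of line bundles on the components of $C$, then every weight summand of $\cP_E$ for the torus $\Aut(E)$ lies in $\LL$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F=F'\oplus F''$, where $F''$ has support $C''$ of class $\gamma$. The obstruction space at $F$ has weight zero, so $m^\pm$ are computed by the ordinary derived fibre. If $E$ is a line bundle, the weight of $\cP_E$ at $F$ is $-\deg E|_{C''}$. This is at most $t(\gamma)$ if and only if $\chi(E|_{C''})\geq\mu D\gamma$, which gives (1).

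Now fix $F$ and let $E$ vary. Each weight summand of $\cP$ is maximal Cohen--Macaulay, so its support is a union of irreducible components. Hence every weight at $E$ occurs at a line bundle specializing to $E$. Semistability is open, so (2) follows.

By symmetry, a weight summand in (3) is supported on the closure of the line bundles of one multidegree. On this closure the Euler characteristics of the restrictions to all subcurves are bounded, so it is quasi-compact. A coherent object of $\IndL$ with quasi-compact support is compact.
\end{proof}

\section{The Whittaker functor and Wilson/Hecke operators}\label{sec:wh}

\subsection{The Whittaker functor}
Let $N$ be the derived stack of rank one coherent sheaves $J$ on $\bS$, with no zero-dimensional subsheaves and with trivialized determinant. It is quasi-smooth, and its torsion-free locus is $\coprod_d\Hilb^d$. Let $\M^\dag$ be the stack of extensions
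\[
0\to\cL_F\to J\to F\to0,\qquad F\in\M,
\]
with its projections
\[
\M\xleftarrow{\ p\ }\M^\dag\xrightarrow{\ i\ }N.
\]
The map $p$ is affine and quasi-smooth, being the total space of $\Hom(F,\cL_F)[1]$. Its fibrewise linear functions have central weight $1$. The fibre of $i$ parametrizes invertible subsheaves of $J$, and the relative tangent complex is $\Gamma(F\otimes\cL_F^{-1})$.

The open substack $\PT^d=i^{-1}(\Hilb^d)$ parametrizes pairs $Z\subset C$, with $F=I_{Z/C}$ of degree $-d$. It is proper over $\rB$. In particular $\PT^0=\rB$, and $s=p|_{\PT^0}$ is the Hitchin section $C\mapsto\cO_C$. For $A$ on the component of degree $-d$ we define
\[
\Wh(A)=\Psi\bigl(i_*(p^*A|_{\PT^d})\bigr)\in\W_d .
\]

Stratify $N$ by the Hilbert polynomial of the torsion subsheaf $T\subset J$. This is the first step of the Harder--Narasimhan stratification. The center of a stratum consists of the sheaves $T\oplus J'$ with $J'$ torsion-free, and the cocharacter scales $T$. If $[T]=\gamma$, then
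\begin{equation}\label{eta}
\eta=-\chi(T,J')=-\chi(T)-\gamma(K+\gamma).
\end{equation}
Since $\Ext^2(J',T)=0$, Theorem~\ref{hl}(2) applies. The stack $\M^\dag$ is stratified in the same way. Its strata have the same normal complex $\Hom(T,J')[1]$, and at their centers $F=F'\oplus T$.

\subsection{Compatibility with Hecke operators}
For $X\in\W_d$ and $R\in\Perf(\bS)$, let $\partial_RX\in\W_{d-1}$ be obtained by tensoring with $R$ and taking cohomology in the last variable. Let $\partial X\in\W_{d-r}$ be obtained by restricting the last $r$ variables to $D$, taking cohomology, and passing to the anti-invariant part for $\mathfrak S_r$. Remembering the point of $\Sym^rD$ lifts $\partial X$ to $\W_{d-r}\otimes\QCoh(\Sym^rD)$.

Let $\tau$ be the autoequivalence given by
\[
(\tau A)(F_1)=A(F_1(-D))\otimes\det\Gamma(\cO_{C\cap D}).
\]
It preserves $\LL$.

\begin{lemma}\label{hecke}
There are isomorphisms, natural in $A\in\QCoh(\M)$,
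\[
\partial_R\Wh(A)\cong\Wh(\mathrm H_RA),\qquad \partial\Wh(A)\cong\Wh(\tau A).
\]
The second is induced by restriction along an embedding $\PT^{d-r}\subset\PT^d$. It lifts to $\W_{d-r}\otimes\QCoh(\Sym^rD)$, where on the right we remember $C\cap D$. These isomorphisms commute with one another.
\end{lemma}

\subsection{A vanishing theorem}

\begin{prop}\label{vanish}
There is an $m_0$ such that the following hold for $A\in\IndL$, $m\geq m_0$ and $j\in\mathbb Z$. Write $\Gamma_R=\Gamma(\bS^d,\Wh(A)\otimes R^{\boxtimes d})$.
\begin{enumerate}
\item If $R=\cO_D(jD)$ and $d=r+1$, then $\Gamma_R$ has no anti-invariants.
\item If $R=\cO(mD)$ and $d=mr+w+1$, then $\Gamma_R$ has no anti-invariants.
\item If $R=\cO(-mD)$ and $d=mr-w+1$, then $\Gamma_R$ has no invariants.
\end{enumerate}
\end{prop}
\begin{proof}
We may take $A\in\LL$. In (1), the anti-invariant part of $\rho_*\pi^*R^{\boxtimes d}$ is supported on $\Hilb^{r+1}(D)$. This does not meet the image of $\PT^{r+1}$.

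For a line bundle $R$ put $\Theta_R=\det\Gamma(J\otimes R)^{-1}$. This line bundle on $\M^\dag$ is pulled back from $\M$. In (2), the anti-invariants are $\Gamma(\PT^d,p^*A\otimes\Theta_R)$. At the center of a torsion stratum, $\Theta_R$ has weight $-\chi(T)-\gamma R$. By \eqref{window} and \eqref{eta},
\[
m^+(p^*A\otimes\Theta_R)-\eta\leq-\mu D\gamma-\gamma R+\tfrac12\gamma(K+\gamma).
\]
Only finitely many $\gamma$ occur, so this is negative for large $m$. Bounding the slopes of the subsheaves of $T$ from above exhausts this component of $\M^\dag$ by quasi-compact stratified open sets. Applying Theorem~\ref{hl}(1) on them gives
\[
\Gamma(\PT^d,p^*A\otimes\Theta_R)=\Gamma(\M^\dag,p^*A\otimes\Theta_R).
\]
The central weight of $A\otimes\Theta_R$ is $d-w-\beta R=1$, and $p_*\cO$ has non-negative central weights. So this cohomology vanishes. The argument also allows a twist by a perfect complex on $\rB'$, so the direct image to $\rB'$ vanishes.

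In (3), the invariants are $\Gamma(\PT^d,p^*A\otimes\Theta_R\otimes\Theta_\cO^{-1})$. By Grothendieck duality for $\PT^d\to\rB'$, it suffices to treat
\[
p^*\mathbb DA\otimes\Theta_R^{-1}\otimes\Theta_\cO\otimes\omega_{\M^\dag}.
\]
Here $\mathbb DA$ satisfies \eqref{window} for $w'=-w-\beta(K+\beta)$. The line bundle is pulled back from $\M$, and has the same weights as $\Theta_{R'}$ with $R'=K+\beta+mD$. Since $d-w'-\beta R'=1$, the proof of (2) applies.
\end{proof}

\subsection{The Langlands functor}
Let $\X$ be the derived stack of pure one-dimensional sheaves $E$ on $\bS$ such that
\[
\chi(E(mD))=mr+w,\qquad H^1(E(m_0D))=H^0(E(-m_0D))=0 .
\]
It is of finite type, and it contains $\Xs$ after increasing $m_0$. The \emph{Wilson objects} are $\mathrm W_R=\Gamma(\bS,E\otimes R)\in\Perf(\X)$. Put $\Lambda=\det\Gamma(E|_D)$.

With the induction product, $\W=\prod_d\W_d$ is the free presentable symmetric monoidal dg-category on $\Perf(\bS)^{\mathrm{op}}$. Its generators are $v(R)=R^\vee\in\W_1$, and the internal Hom out of $v(R)$ is $\partial_R$. Let $I$ be the ideal generated by
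\begin{equation}\label{ideal}
\wedge^{r+1}v(\cO_D(jD)),\qquad \wedge^{mr+w+1}v(\cO(mD)),\qquad \Sym^{mr-w+1}v(\cO(-mD))
\end{equation}
for $j\in\mathbb Z$ and $m\geq m_0$. Let $\W'$ be obtained from $\W/I$ by inverting $\wedge^rv(\cO_D)$. The exterior square of this object is zero in $\W/I$. So by \cite[Corollary 2.22]{Ro}, $\W'$ is the category of sequences
\begin{equation}\label{seq}
X_m\in I^\perp\subset\W,\qquad X_m\cong\partial X_{m+1}\qquad(m\gg0).
\end{equation}

\begin{prop}\label{tannaka}
The assignment $v(R)\mapsto\mathrm W_R^\vee$ gives an equivalence $\W'\simeq\QCoh(\X)$. An object $G$ of central weight $-d$ corresponds to the sequence
\[
X_m=\Gamma\bigl(\X,G\otimes\Lambda^{-m}\otimes E^{\boxtimes(d+mr)}\bigr).
\]
\end{prop}
\begin{proof}
Say that $V$ \emph{has rank $a$} if $\wedge^{a+1}V=0$ and $\wedge^aV$ is invertible. By \cite[Theorem 3.1]{Iw}, $\QCoh(B\GL_a)$ is the universal category with an object of rank $a$.

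Let $V'\to V\to V''$ be a triangle with $\wedge^{a+1}V'=\wedge^{b+1}V''=0$. Then $\wedge^{a+b+1}V=0$ and $\wedge^{a+b}V=\wedge^aV'\otimes\wedge^bV''$. So $V$ has rank $a+b$ if and only if $V'$ and $V''$ have ranks $a$ and $b$. Choose a finite map $\phi\colon\bS\to\mathbb P^2$ such that $D$ is the preimage of a line. The Euler sequence on this line shows that every $v(\cO_D(jD))$ has rank $r$ in $\W'$. The cone of $\cO(-mD)\to\cO(mD)$ is filtered by these sheaves. Hence $v(\cO(mD))$ has rank $mr+w$ for $m\geq m_0$.

We now compute the universal category in which the last property holds and the objects $\Sym^{mr-w+1}v(\cO(-mD))$ vanish. First replace $\bS$ by $\mathbb P^2$. By Beilinson's theorem and \cite{Iw}, the conditions for $m_0,m_0+1,m_0+2$ give $\QCoh$ of the derived stack of modules over the Beilinson algebra with the prescribed dimensions. The remaining conditions kill perfect complexes, so they remove the supports of these complexes.

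A point which survives is a complex $E$ of vector bundles in degrees $[-2,0]$. For $m\geq m_0$, the complex $\Gamma(E(m))$ is even of total dimension $mr+w$, and $\Gamma(E(-m))$ is odd. Since $\mathcal H^{-2}(E)$ is torsion-free, $E$ must be a pure one-dimensional sheaf with the vanishings which define $\X$. Conversely such sheaves survive, and they form an open substack.

Passing from $\mathbb P^2$ to $\bS$ adds a $\phi_*\cO$-module structure on $E$. Resolve $\phi_*\cO$ by free algebras on sums of line bundles. Then module structures, over any commutative dg-algebra, are corepresented by a colimit of algebras $\Sym(\Hom(E(a),E)^\vee)$. These are connective, so the relative spectrum of the colimit is the derived moduli stack $\X$.

Finally, the conditions defining $\W'$ hold in $\QCoh(\X)$. So the two categories have the same universal property. The formula for $X_m$ is the right adjoint of $\W\to\QCoh(\X)$.
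\end{proof}

For $A\in\IndL$ put $A_m=\tau^{-m}A$. By Lemma~\ref{hecke}, pairing some of the variables of $\Wh(A_m)$ with perfect complexes amounts to applying Hecke operators. So Proposition~\ref{vanish} gives $\Wh(A_m)\in I^\perp$, and these objects form a sequence \eqref{seq}. We obtain a continuous functor
\[
\bL\colon\IndL\to\QCoh(\X),
\]
which sends the component of degree $\chi_\beta$ to central weight $\chi_\beta$.

\begin{prop}\label{props}
The functor $\bL$ has the following properties.
\begin{enumerate}
\item $\Gamma(\X,\bL A)=\Gamma(\rB,s^*A)$.
\item $\bL(\mathrm H_RA)=\mathrm W_R\otimes\bL A$ and $\bL(\tau A)=\Lambda\otimes\bL A$.
\item $\bL$ commutes with push-forward along the graphs of the maps from $\M$ and $\X$ to $\Sym^rD$.
\item For $A\in\LL$ and $P\in\Perf(\X)$, the direct image of $P\otimes\bL A$ to $\rB'$ is coherent.
\item If $x\colon\Spec k\to\X$ is a sheaf $E$ with reduced support in $\rB$, then the sequence $\Wh(\tau^{-m}\cP_E)$ corresponds to $x_*k$.
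\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is the case $d=0$. Parts (2) and (3) follow from Lemma~\ref{hecke}. For (3) one uses that the anti-invariant part of $(E|_D)^{\boxtimes r}$ is $\Lambda$, placed at the point $C\cap D$ of $\Sym^rD$.

By Proposition~\ref{tannaka} and duality, tensor products of the $\mathrm W_R$ and of $\Lambda^{\pm1}$ generate $\Perf(\X)$. So (4) follows from (1)--(3), as $s$ is quasi-smooth.

Part (5) is the construction of $\cP_E$ by descent. Indeed each $\Hilb^d(C)$ embeds, by Lemma~\ref{hecke}, into an open subset of some $\Hilb^{d+mr}(C)$ on which descent applies. The two sets of transition maps agree where $Z$ is reduced and lies in the smooth locus of $C$, hence everywhere.
\end{proof}

By (3), $\bL A$ is a direct image from the preimage of $\rB'$. We replace $\X$ by this preimage, which is an open substack of $\M(\beta,w)$.

\section{Full faithfulness}\label{sec:ff}

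\begin{thm}\label{ff}
The functor $\bL$ is fully faithful on $\LL$. In case (a) it is fully faithful on $\IndL$.
\end{thm}

In case (b) we need a strict inequality in \eqref{window}.

\begin{lemma}\label{strict}
For $A\in\LL$ there is a constant $c>0$ with the following property. If $F=F'\oplus T$ with $\mu(T)<\mu(F)-c$, and $\nu$ scales $T$, then $m^+(A,\nu)<t([T])$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ff}]
Let $A,A'$ have degree $-d$, and put $d_m=d+mr$. We identify the components of $\M$ of degrees $-d_m$ by means of $\tau$. Put
\[
X_m=i_*p^*A_m,\qquad Y_m=i_*p^*A'_m,\qquad \mathcal H_m=\Hom_{\Hilb^{d_m}}(X_m,Y_m).
\]
Then $\Hom(\bL A,\bL A')=\lim_m\mathcal H_m$.

\step{1}{Extension across the torsion strata}
Let $N_\circ\subset N$ be the open substack where $D[T]\leq r$ and $H^0(T\otimes\cL^{-1})=0$ for all line bundles $\cL$ of class $-\beta$. It is quasi-compact for each $m$, and it inherits the torsion stratification. Over $N_\circ$ every non-zero map $\cL\to J$ is injective, and is determined by its divisor. Therefore the stack $\overline{\M}^\dag$ of all such maps is proper over $N_\circ$, and
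\[
\M^\dag|_{N_\circ}\to\rB'\times N_\circ
\]
is a quasi-smooth closed immersion.

At the center of a stratum, the conormal bundle of this immersion has weights $0$ and $-1$. The weight $-1$ has multiplicity $-\chi(T)-\gamma\beta$. Suppose first that $A$ and $A'$ are coherent. By \eqref{window} and \eqref{eta}, the push-forwards of $p^*A_m$ and $p^*A'_m$ to $\rB'\times N_\circ$ satisfy
\begin{equation}\label{Nwindow}
t(\gamma)-\eta-K\gamma\leq m^-,\qquad m^+\leq t(\gamma).
\end{equation}
The decomposition of Theorem~\ref{hl}(2) on $\rB'\times N_\circ$ is the product of the one on $N_\circ$ with $\Perf(\rB')$. So push-forward to $N_\circ$ respects the ind-completions of its two summands.

In case (a) we have $K\gamma<0$. Removing the strata one at a time, we get
\[
\Hom_{N_\circ}(X_m,Y_m)\xrightarrow{\sim}\mathcal H_m .
\]
The ind-completed summands are closed under colimits, so this holds for all $A,A'\in\IndL$. Put $N'=N_\circ$.

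In case (b), take $c$ from Lemma~\ref{strict} for $A'$. Let $N'\subset N_\circ$ be the open substack where all subsheaves of $T$ have slope less than $\mu(F)-c$. On $N'$ the second inequality in \eqref{Nwindow} is strict for $Y_m$. So again $\Hom_{N'}(X_m,Y_m)\cong\mathcal H_m$.

\step{2}{Restriction to a bounded part of $\M$}
Let $U\subset\M$ be a quasi-compact open set, and let $m\gg0$. Then $p$ is a vector bundle over $U$, and there are no non-zero maps from line bundles of class $-\beta$ to sheaves in $U$. Let $N_U\subset N_\circ$ be the complement of the image of $\overline{\M}^\dag\setminus p^{-1}U$. Then $i\colon p^{-1}U\to N_U$ is a closed immersion, with normal bundle $\mathcal V=H^1(F\otimes\cL_F^{-1})$.

Consequently $\Hom_{N_U}(X_m,Y_m)$ has a finite filtration with graded pieces
\[
\Hom_U(A,A'\otimes\wedge^j\mathcal V\otimes p_*\cO)[-j].
\]
The bundle $\mathcal V$ and the linear functions on the fibres of $p$ have central weight $1$. So only $j=0$ and the constant functions contribute, and
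\begin{equation}\label{NU}
\Hom_U(A,A')\xrightarrow{\sim}\Hom_{N_U}(X_m,Y_m).
\end{equation}

In case (b), a point of $p^{-1}U$ outside $N'$ is an extension which splits over a saturated subsheaf $T\subset F$ of slope at least $\mu(F)-c$. These $T$ form a bounded family which is independent of $m$, up to twist. The map $\Ext^1(F,\cL_F)\to\Ext^1(T,\cL_F)$ is surjective, and its rank tends to infinity with $m$. So the fibrewise codimension of the complement of $N'$ tends to infinity. Since $A$ and $A'$ are bounded on $U$, restriction from $N_U$ to $N_U\cap N'$ is an isomorphism in any given cohomological degree for $m\gg0$.

\step{3}{Passage to the limit}
Choose an increasing exhaustion of $\M$ by quasi-compact open sets $U_m$ containing the image of $\M^\dag|_{N_\circ}$. The functor gives a map of towers
\[
\alpha_m\colon\Hom_{U_m}(A,A')\to\mathcal H_m.
\]
Fix $m$ and a degree $j$, and put $U=U_m$. For $m'\gg m$, Steps 1 and 2 give a map
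\[
\psi\colon H^j\mathcal H_{m'}\to\Ext^j_U(A,A').
\]
By construction $\psi\alpha_{m'}$ is the restriction map. Moreover $f$ and $\psi(f)$ induce the same morphism over $\Hilb^{d_{m'}}\cap N_U$.

The functor $\partial^{m'-m}$ is computed by restriction to $\PT^{d_m}\subset\PT^{d_{m'}}$, which lies over $U$. It therefore kills the local cohomology of $Y_{m'}$ along the complement of $N_U$. Hence the image of $f$ in $H^j\mathcal H_m$ is $\alpha_m\psi(f)$.

Thus $\alpha$ is a pro-isomorphism in each degree, and it induces an isomorphism on the limits.
\end{proof}

\section{Whittaker normalization}\label{sec:norm}

\subsection{The vacuum object}
By (M2), the image of $s$ is closed in the semistable locus and consists of stable sheaves. As in \cite[Section 4.2]{To1}, Theorem~\ref{toda} then gives an object $s_!\cO_\rB\in\LL$ which corepresents $\Gamma(\rB,s^*(-))$. Put
\[
\cA=\bL(s_!\cO_\rB),\qquad \cQ=\mathrm{Cone}(\cO_\X\to\cA),
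\]
where the map is given by Proposition~\ref{props}(1).

By Theorem~\ref{ff} and Proposition~\ref{props}(2), $\bL(\LL)$ is a thick subcategory which is stable under tensoring with $\Perf(\X)$. It is right orthogonal to $\cQ$. Therefore $\bL$ has a left adjoint $\Phi$, which preserves compact objects and satisfies
\[
\bL\Phi(G)=\cA\otimes G .
\]
The Whittaker normalization is the assertion that $\cA$ is the direct image of $\cO_{\Xs}$.

\begin{lemma}\label{dich}
Suppose that $\cA$ is a direct image from an open substack $\X_1$, and let $x$ be a closed point of $\X_1$. Then $x^*\cA=0$ or $x^*\cQ=0$. In the second case, the fibre of $\cA$ at every generization of $x$ is non-zero.
\end{lemma}
\begin{proof}
On $\X_1$ we have $\Hom(\cQ\otimes G,\cA\otimes P)=0$ for all perfect $P$ and all $G$. If $x^*\cQ\neq0$, then $\cQ\otimes x_*k$ is a non-zero sum of shifts of $x_*k$. In characteristic zero, the localizing tensor ideal generated by $x_*k$ contains every object supported at $x$. Taking $P$ with support $\{x\}$, we get $\cA\otimes P=0$.

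Suppose that $x^*\cQ=0$, and pull back to a discrete valuation ring $R$ centered at $x$. The composition of $R\to\cA\otimes R$ with the completion map is $R\to\widehat R$. So $\cA\otimes R$ is not torsion.
\end{proof}

\subsection{Semistability of the support}

\begin{prop}\label{support}
Every object $\bL A$ is a direct image from $\Xs$.
\end{prop}
\begin{proof}
First let $x\colon\Spec k\to\X$ be an unstable line bundle $E$ on a reduced curve $C$. We claim that $V=x^*\cA$ is zero.

Put $A=\Phi(x_*k)$, so that $\bL A=x_*k\otimes V$. By Proposition~\ref{props}(5), $i_*p^*A$ and $i_*p^*\cP_E\otimes V$ are isomorphic on $\Hilb\cap N_U$ in all large degrees. There $i$ is a closed immersion. Over sheaves with reduced support, $\PT^d$ is open in a vector bundle, with complement of fibrewise codimension at least two. So $p^*$ is fully faithful on sheaves of a fixed central weight.

Hence near the fibre over $C$ the cohomology sheaves of $A$ are sums of copies of $\cP_E$. If $V\neq0$, then moreover the derived fibre of $A$ is non-zero at each point over $C$. So at $F'\oplus F''$ the regularized fibre of $A$ is non-zero, and has the same weight as $\cP_E$. This contradicts Lemma~\ref{arinkin}(1), and the claim follows.

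Next, every unstable sheaf is a specialization of such a line bundle. Indeed, a Harder--Narasimhan stratum is smooth over its center. By (M1) we may deform the graded pieces to line bundles on distinct smooth curves. For line bundles on curves $C'$, $C''$ with no common component, the sheaf $\mathcal Ext^1$ is invertible on $C'\cap C''$. A generator of it defines an extension which is a line bundle on $C'+C''$. Now iterate.

Stratify $\X\setminus\Xs$ by finitely many gerbes. Suppose inductively that $\cA$ is a direct image from an open set $\X_1$ in which one of these strata is closed. After extending $k$, any given point $x$ of the stratum becomes a closed point of $\X_1$. By the above and Lemma~\ref{dich}, $x^*\cA=0$. So $\cA$ has no local cohomology along the stratum, and we may remove it. Thus $\cA$ is a direct image from $\Xs$.

If $P$ is perfect and is supported off $\Xs$, then $\bL\Phi(P)=0$, and so $\Phi(P)=0$ by Theorem~\ref{ff}. Hence $\Hom(P,\bL A)=0$ for all $A$.
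\end{proof}

From now on we regard $\bL$ as a functor to $\QCoh(\Xs)$. By Lemma~\ref{arinkin}(2) and Proposition~\ref{props}(5), $x_*k$ lies in the image of $\bL$ when $x\in\Xs$ has reduced support. It is then a retract of $\cA\otimes x_*k$. Hence
\begin{equation}\label{red}
x^*\cA\neq0\quad\text{if $x\in\Xs$ has reduced support.}
\end{equation}

\subsection{The equivalence in case (a)}

\begin{prop}\label{fano}
In case (a) we have $\cA=\cO_{\Xs}$, and $\bL\colon\IndL\to\IndCoh(\Xs)$ is an equivalence.
\end{prop}
\begin{proof}
Since $\bL$ is fully faithful on $\IndL$, we have $\cA\otimes\cQ=0$. So at each point exactly one of $\cA$ and $\cQ$ has a non-zero fibre. By \eqref{red}, $\cQ$ vanishes over reduced curves. By Lemma~\ref{dich}, it suffices to show that $\cA$ is non-zero at every closed point $E=\bigoplus_jE_j$. Here the $E_j$ are stable, and need not be distinct.

Let $\mathcal F$ be the stack of filtered sheaves whose graded pieces are semistable with the invariants of the $E_j$. Let $Y$ be the product of the good moduli spaces of the graded pieces. Then $\mathcal F$ is proper over the smooth stack $\Xs$. By Proposition~\ref{props}(4), for every coherent $G$ on $\mathcal F$ the direct image of $\cQ\otimes G$ to $\rB'$ is coherent. Since $Y$ is projective over $\rB'$, Beilinson's resolution shows that the direct image to $Y$ is also coherent.

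The variety $Y$ is smooth at $y=(E_j)_j$. The fibre $\mathcal F_y$ is a quotient $V/H$. Here $H$ is the automorphism group of the split filtration, so it is connected and solvable, and $V$ is an affine space which a cocharacter of $H$ contracts to the fixed point $0$.

Every character $\theta$ of $H$ extends to a twisted line bundle over a neighbourhood of $y$. The direct image of $\cQ\otimes\theta$ is perfect there, and it is generically zero by (M1). Hence $\chi(\mathcal F_y,\cQ\otimes\theta)=0$. Characters generate the Grothendieck group of $V/H$, so $\chi(\mathcal F_y,\cQ\otimes G)=0$ for every coherent $G$ on $\mathcal F_y$.

If the fibre of $\cA$ at $E$ were zero, the structure sheaf $G$ of $0/H$ would give $\chi(BH,\cO[1])=-1$. This is a contradiction, so $\cQ=0$. Then $\bL\Phi=\mathrm{id}$ on $\QCoh(\Xs)=\IndCoh(\Xs)$.
\end{proof}

\section{Dolbeault Langlands for symplectic surfaces}\label{sec:symp}

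In the first two subsections we are in case (b). The stack $\Xs$ is now singular, and we must distinguish $\Coh(\Xs)$ from $\Perf(\Xs)$.

\subsection{Coherence}

\begin{lemma}\label{prim}
If $\cA$ is coherent, then $\cA=\cO_{\Xs}$ and $\bL\Phi=\mathrm{id}$. This is so if $(\beta,w)$ is primitive.
\end{lemma}
\begin{proof}
By Lemma~\ref{dich}, the supports of $\cA$ and $\cQ$ are disjoint closed sets which cover $\Xs$. By (M1) and \eqref{red}, the support of $\cA$ meets every component. So $\cQ=0$. If $(\beta,w)$ is primitive, then $\Xs$ is a $\Gm$-gerbe over a scheme projective over $\rB'$, and $\cA$ is coherent by Proposition~\ref{props}(4).
\end{proof}

\begin{prop}\label{coh}
For $A\in\LL$, the object $G=\bL A$ is coherent.
\end{prop}
\begin{proof}
\step{1}{An auxiliary curve}
Write $\beta=n_0h$. Let $n$ be a large prime, $\tilde\beta=nh$ and $\beta_0=\tilde\beta-\beta$. Let $\tilde w$ be the least integer with $\tilde w/n>w/n_0$. Objects attached to $(\tilde\beta,\tilde w)$ carry a tilde. Then $(\tilde\beta,\tilde w)$ is primitive, and
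\begin{equation}\label{gap}
\tilde\mu>\mu,\qquad(\mu D\gamma,\tilde\mu D\gamma]\cap\mathbb Z=\emptyset\quad\text{for }\gamma=h,2h,\dots,\beta.
\end{equation}
These choices depend only on $(\beta,w)$. We assume that $D$ was chosen to serve for $\tilde\beta$ as well.

Fix a smooth curve $C_0$ of class $\beta_0$. Let $\rB_1\subset\rB$ be the open set of curves which avoid $C_0\cap D$. As $C_0$ varies these sets cover $\rB$, so it suffices to prove that $G$ is coherent over $\rB_1$. We replace $A$ and $G$ by their localizations to $\rB_1$. This does not change morphisms from $A$ to objects which live over $\rB_1$.

Choose an open subset of $\tilde\rB'$ in which $\rB_1+C_0$ is closed, and a perfect complex $\kappa$ on it with this support. We restrict $\tilde\X^{\mathrm{ss}}$ to this open subset. For $G'\in\QCoh(\tilde\X^{\mathrm{ss}})$ of the same central weight $-d$ as $G$, put
\[
A'=\tilde\Phi(G'\otimes\kappa).
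\]
By Lemma~\ref{prim}, $\tilde\bL A'=G'\otimes\kappa$.

On the formal neighbourhood of $\rB_1+C_0$, the divisor $\tilde C\cap D$ has a part of degree $r$ lying in $D^\circ=D\setminus C_0$. Using only this part, define $\partial^\circ$, $\tau^\circ$ and $\Lambda^\circ$ as before. By Remark~\ref{local}, Lemma~\ref{hecke} holds for $\partial^\circ$ and $\tau^\circ$. So $\tilde\bL$ takes $\tau^\circ$ to $\Lambda^\circ\otimes(-)$. On $\Wh(A_m)$ we have $\partial^\circ=\partial$. Put $A'_m=(\tau^\circ)^{-m}A'$. Then $\partial^\circ$ makes
\[
\mathcal H_m=\Hom_{\W_{d+mr}}\bigl(\Wh(A_m),\widetilde\Wh(A'_m)\bigr)
\]
into a tower. We compute its limit in two ways.

\step{2}{The spectral computation}
Let $\cS$ be the stack of pairs $E\subset\tilde E$ with $E\in\Xs|_{\rB_1}$ and $\tilde E\in\tilde\X^{\mathrm{ss}}$. Let $q$ and $\sigma$ be its two projections. By \eqref{gap}, the quotient $\tilde E/E$ is pure.

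By Proposition~\ref{tannaka} and adjunction, $\mathcal H_m$ is the complex of morphisms to $G'$ from the direct image to $\tilde\X^{\mathrm{ss}}$ of
\[
G\otimes\Sym^{d+mr}\bigl(\Hom(E,\tilde E)^\vee\bigr)\otimes(\Lambda^{-1}\otimes\Lambda^\circ)^m\otimes\kappa^\vee .
\]
The symmetric algebra is the algebra of functions on the stack of maps $\varphi\colon E\to\tilde E$. The transition maps multiply by the determinant of $\varphi|_{D^\circ}$. Inverting this determinant cuts out the injective maps, because $D$ meets every curve. Hence
\begin{equation}\label{spec}
\lim_m\mathcal H_m=\Hom(\sigma_*q^*G\otimes\kappa^\vee,G').
\end{equation}

\step{3}{The automorphic computation}
Apply Lemma~\ref{ct} to $A'$, for the filtrations $0\to F_0\to\tilde F\to F\to0$ with $[F]=\beta$. The lemma extends to $A'$ by colimits. Let $\rB_0$ be the derived scheme of curves of class $\beta_0$. Restrict the constant term to the locus $F_0=\cO_{C'}\otimes\cL_F$ with $C'\in\rB_0$, and push forward to $\M$. We get an object $A^\sharp\in\IndCoh(\M)$, which depends continuously on $A'$.

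Suppose that a summand of $F$ of class $\gamma$ is scaled. Then the normal complex $\Hom(F_0,F)[1]$ has total weight $\gamma\beta_0$, and the lower bound given by Lemma~\ref{ct} is
\[
\tilde t(\gamma)-\gamma(\tilde\beta-\gamma)+\gamma\beta_0=\tilde t(\gamma)-\gamma(\beta-\gamma).
\]
By \eqref{gap} we may replace $\tilde t$ by $t$ here. For $\gamma=\beta$, this says that $t(\beta)$ is the lowest possible weight on $F$; this is the weight we take for $A^\sharp$. For the other $\gamma$ it says that $A^\sharp\in\IndL$, since the upper bounds in \eqref{window} follow from the lower ones.

Adding $C'$ to the curve defines a map $\PT^d\times\rB_0\to\widetilde\PT^d$ over $\Hilb^d$. It is the base change of the map which forgets the filtration: the preimage of $F_0$ in a torsion-free $J$ must be a line bundle, by its Euler characteristic. The counit of adjunction therefore gives maps
\[
\Wh(A^\sharp_m)\to\widetilde\Wh(A'_m).
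\]
They commute with the transitions, since both are induced by the same correspondence on the Hilbert scheme. So we get a map $\Hom(A,A^\sharp)\to\lim\mathcal H_m$. We check that the three steps in the proof of Theorem~\ref{ff} show it to be an isomorphism. We define $N_\circ$ using line bundles of both classes $-\beta$ and $-\tilde\beta$.

For the first step, the target now satisfies $m^+\leq\tilde t(\gamma)<t(\gamma)$. So morphisms extend to all of $N_\circ$, with no compactness assumption on $A'$.

For the second step, take $m\gg0$. Over $N_U$, every subsheaf $\tilde\cL\subset J$ of class $-\tilde\beta$ lies in $\cL_F$. So $\M^\dag\times_N\tilde\M^\dag$ is a derived thickening of $\M^\dag\times\rB_0$. Its structure sheaf is filtered by the complexes $\wedge^jH^1(F\otimes\tilde\cL^{-1})^\vee[j]$. The terms with $j>0$, and the non-constant functions along the fibres over the stack of filtrations, raise the weight on $F$ above $t(\beta)$. Hence \eqref{NU} holds with $A^\sharp$ in place of $A'$.

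For the third step, $(\partial^\circ)^{m'-m}$ restricts the target to subschemes $Z$ which contain $C\cap(m'-m)D$ for some $C\in\rB_1$. The only curve of class $\beta$ which can contain such a $Z$ is $C$, and then $(Z,C)\in\PT^{d+mr}$. So these $Z$ lie in $N_{U_m}$, as required.

Thus $\lim\mathcal H_m=\Hom(A,A^\sharp)$.

\step{4}{Conclusion}
Since the original $A$ is compact, the functor \eqref{spec} of $G'$ is continuous. So $\sigma_*q^*G\otimes\kappa^\vee$ is perfect. On the support of $\kappa$ the map $\sigma$ is a closed immersion, and $\tilde E/E$ is a line bundle $E_0$ on $C_0$. Near this locus, $\cS$ is open in the vector bundle with fibre $\Ext^1(E_0,E)$ over the stack of pairs $(E,E_0)$.

On $\cS$, the complex $\kappa$ has the same support as a Koszul complex of the point $C_0\in\rB_0$, so locally they generate the same thick subcategory. It follows that $G$ is coherent near every $E$ which has a stable extension $\tilde E$ by such an $E_0$.

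Every $E$ has one. Subsheaves of $E$ do not destabilize $\tilde E$, since $\mu<\tilde\mu$. By \eqref{gap}, $\tilde E$ has a destabilizing quotient supported on $C$ only if its class dies in $\Ext^1(E_0,E'')$, for some quotient $E''$ of $E$ of slope $\mu$. These quotients form a family of bounded dimension. Each imposes $\beta_0[E'']$ conditions, and this exceeds that dimension when $n$ is large.
\end{proof}

\subsection{Essential surjectivity}
Singular supports \cite{AG} on $\Xs$ are closed subsets of the stack $\mathrm{Sing}$ of pairs $(E,\xi)$, where $\xi$ is an endomorphism of $E$.

\begin{lemma}\label{dense}
The pairs with $\xi$ semisimple are dense in $\mathrm{Sing}$.
\end{lemma}

\begin{prop}\label{surj}
In case (b), $\bL\colon\LL\to\Coh(\Xs)$ is an equivalence.
\end{prop}
\begin{proof}
Let $\mathcal D$ be the image. It is a thick subcategory stable under tensoring with $\Perf(\Xs)$.

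Consider the generic point of a component of $\mathrm{Sing}$. After extending $k$ it is a pair $(E,\xi)$. By Lemma~\ref{dense}, and by (M1) applied to the eigensheaves of $\xi$, the sheaf $E$ is a sum of line bundles on distinct smooth curves. By Lemma~\ref{arinkin}(3) and Proposition~\ref{props}(5), the skyscraper sheaf at $E$ lies in the image. Its singular support contains $(E,\xi)$.

Over the extension, $\LL$ is generated by objects defined over $k$. So some object of $\mathcal D$ has the given component in its singular support. Taking a direct sum, we find $G\in\mathcal D$ whose singular support is all of $\mathrm{Sing}$.

We conclude as in \cite{St}. Let $G'\in\IndCoh(\Xs)$ be right orthogonal to $\mathcal D$. This property is preserved by tensoring with $\QCoh(\Xs)$. So $\Hom(G,G')=0$ after pull-back to any smooth affine chart.

Present the chart as the zero locus of $f_1,\dots,f_e$ on a smooth affine variety $Y$. By Koszul duality \cite{Is}, $G$ and $G'$ become graded matrix factorizations of $\sum u_jf_j$ on $Y\times\mathbb A^e$, and $G$ is supported on the whole critical locus. At a field-valued point of the critical locus, the fibre of $\Hom(G,G')$ is the Hom between the fibres. So all fibres of $G'$ vanish, and $G'=0$. Hence $\mathcal D=\Coh(\Xs)$.
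\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{fano} and~\ref{surj} give the equivalence. It remains to prove that it is $\rB$-linear.

By Proposition~\ref{props}(3), the equivalence is local over $\rB'$. Let $\mathcal C$ be the sheaf of Hochschild cochains of either side. The two linear structures are two maps of $E_2$-algebras $\cO_\rB\to\mathcal C$. Proposition~\ref{props}(3) identifies their restrictions to $\cO_{\rB'}$ as maps of associative algebras.

In case (a) the stack $\Xs$ is smooth. In case (b), its truncation is a local complete intersection of excess dimension one, by (M3) and the proof of Lemma~\ref{dense}. So $\cO_{\Xs}$ has cohomology in degrees $0$ and $-1$ only. By (M1), neither cohomology sheaf has sections supported over singular curves. The same holds for the direct image of $\cO_{\Xs}$ under the diagonal, which is affine. The endomorphisms of this object compute $\mathcal C$. Hence $\mathcal H^j(\mathcal C)=0$ for $j<-1$, and $\mathcal H^{-1}(\mathcal C)$ has no sections supported over singular curves.

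Since $\rB\to\rB'$ is a closed immersion, the space of algebra maps $\cO_\rB\to\mathcal C$ under $\cO_{\rB'}$ is then discrete. Two such maps differ by a homomorphism with values in $\mathcal H^{-1}(\mathcal C)$. So it suffices to compare our two maps over smooth curves.

There $\PT^d$ is the relative symmetric power of the universal curve, and the Poincar\'e bundle pulls back to $E^{\boxtimes d}$ on its relative Cartesian power. So $\bL$ is inverse to the relative Fourier--Mukai transform. This is $\rB$-linear, compatibly with the identification given by $C\cap D$.

Thus the two maps agree as maps of associative algebras. Since $\mathcal H^j(\mathcal C)=0$ for $j<-1$, they agree as maps of $E_2$-algebras.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:higgs}]
For $\GL_n$, our indices differ from those in the statement by multiples of $n$, and both categories are periodic. So we need only show that $\bL(\LL_{\mathcal N})=\Coh_{\mathcal N}(\Xs)$.

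Let $G,G'$ be coherent on a semistable stack, or on a product of such stacks. Locally over the good moduli space, $\Ext^*(G,G')$ is a finite module over the invariant functions on $\mathrm{Sing}$. It is supported on the image of the singular support of $G$, and on all of this image if $G'=G$ \cite{AG}. The invariants of positive degree in $\xi$ cut out the nilpotent cone. So the following are equivalent: $G\in\Coh_{\mathcal N}$; $\Hom(G,G)$ is bounded; $\Hom(G',G)$ is bounded for all $G'$.

The decomposition in Theorem~\ref{toda} restricts to nilpotent singular supports \cite{PT}. Hence $\LL_{\mathcal N}$ is generated by objects with bounded endomorphism complexes, and $\bL(\LL_{\mathcal N})\subset\Coh_{\mathcal N}$.

Conversely let $\bL A\in\Coh_{\mathcal N}$. Let $A_1\to A$ be the non-zero semiorthogonal component of $A$ which is left orthogonal to the others. Then $\Hom(A_1,A_1)=\Hom(A_1,A)$ is bounded, so $A_1\in\LL_{\mathcal N}$. Now apply induction to the cone.
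\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bps}]
If $(\beta,w)$ is primitive, the only non-zero summand in Theorem~\ref{toda} is the semistable one \cite[Theorem 1.2]{To4}.
\end{proof}

\section{Proofs of some lemmas}\label{sec:lem}

\subsection{Proof of Lemma~\ref{ct}}
Work on a smooth chart which is equivariant for a torus containing $\lambda$ and $\nu$. Write it as the zero locus of a section of a representation $V$ on a smooth scheme $Y$. The stack of filtrations is cut out by the even and odd generators of positive $\lambda$-weight.

By the Koszul--Tate resolution, $\sigma^!A$ is filtered by the $!$-restriction of $A$ to the attracting locus in $Y$, tensored with symmetric powers of $V^{<0}[-2]$. These powers lower the $\lambda$-weight. So do the functions and the Lie algebra cohomology along the fibres of $q$.

The top weight part is therefore the top weight part of $A|_{Y^\lambda}$, up to a shift and the determinant of the normal directions. It is coherent over the Koszul algebra of $V^\lambda$. Its regularized fibre is the top weight part of the regularized fibre of $A$, with the same twist. The inequality follows, because $c_1((V^\vee)^{>0})$ is linear on each closed chamber. For $\nu=n\lambda+\nu'$ and $n\gg0$, the largest $\nu$-weight is attained on the top weight part, which gives equality. \qed

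\subsection{Proof of Lemma~\ref{hecke}}
Let $\Hilb^{d-1,d}$ be the nested Hilbert scheme. The map
\[
X^{d-1}\times_{\Hilb^{d-1}}\Hilb^{d-1,d}\to X^d
\]
is $\mathfrak S_{d-1}$-equivariant and takes $\cO$ to $\cO$; see \cite{Ha} and \cite[Section 4.5]{To1}. The base change of $\Hilb^{d-1,d}$ to $\PT^d$ is the base change of the Hecke correspondence to $\PT^{d-1}$. Indeed both classify surjections $J_1\to\cO_x$ with a null-homotopy on $\cL_F$. This gives the first isomorphism.

For the second, we may restrict to the open subset of $\Hilb^d$ where $Z\cap D$ has length at most $r$. It contains the image of $\PT^d$. Let $Y$ be the closed subscheme where $W=Z\cap D$ has length $r$. It classifies invertible quotients $J|_D\to\cO_D(-W)$ of degree $-r$.

The kernel of $J\to\cO_D(-W)$ is $J_1(-D)$, where $J_1\in\Hilb^{d-r}$ is the ideal of the residual subscheme. Conversely, $J$ is recovered from the invertible subsheaf $\cO_D(-W)\subset J_1|_D$ of colength $r$. So $Y\to\Hilb^{d-r}$ is smooth of relative dimension $r$. In particular $Y$ is smooth of the expected codimension $r$, and it has no derived structure.

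Over $\PT^d$, the composite $\cL_F|_D\to\cO_D(-W)$ is an isomorphism. So a lift to $Y$ is the same as a splitting of the extension along $D$, that is, an extension of $F(D)$ by $\cL_F$. Thus
\[
\PT^d\times_{\Hilb^d}Y=\PT^{d-r}.
\]

It remains to identify the kernel $\mathcal K$ of $\partial\Psi$. It is the anti-invariant part, for $\mathfrak S_r$, of the restriction of $\cO_{X^d}$ to $\bS^{d-r}\times D^r$. We claim that it is the pull-back of $\cO_{X^{d-r}}$ to $Y$, tensored with $\det\Gamma(\cO_W)$.

By \cite{Ha}, $X^d$ is Cohen--Macaulay, and local equations of $D$ in the $d$ variables form a regular sequence on it. So $\mathcal K$ is Cohen--Macaulay of codimension $r$, and at its generic points the first $d-r$ points lie off $D$. Where this last condition holds, the Hilbert scheme factorizes. There the claim is the fact that $\Psi^{-1}(\cO_D^{\boxtimes r})$ is the structure sheaf of $\Hilb^r(D)$. It follows that $\mathcal K$ is a vector bundle on $Y$, and that the claim holds off one irreducible divisor.

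At a general point of this divisor, $W$ is reduced and $Z$ has one double point transverse to $D=\{x=0\}$. Near that double point, $X^2$ has coordinates $a,b,x_1,x_2$, where the two points lie on the line $y=a+bx$. Choosing both of them among the last $r$ points gives no anti-invariants, because the double point is not in $\Hilb^2(D)$. Choosing one gives $k[a,b,x_1]$, which is the coordinate ring of $Y$. So the isomorphism extends across the divisor, and hence to all of $Y$. It is linear over $\Sym^rD$ by construction.

Finally, composing two of our isomorphisms in the two possible orders gives two isomorphisms of Cohen--Macaulay kernels. They agree at the generic points, by the same local description. So they are equal. \qed

\begin{remark}\label{local}
Hilbert schemes factorize over disjoint supports, so the second isomorphism is local near $W$. It therefore applies to curves of any class, with $D$ replaced by an open subset $D^\circ$. What is needed is that the complexes be supported over a locus on which $C\cap D^\circ$ is finite of degree $r$.
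\end{remark}

\subsection{Proof of Lemma~\ref{strict}}
Call an ordered decomposition $F=F_1\oplus\dots\oplus F_l$ \emph{tight} if $m^+(A,\lambda)$ attains its upper bound for a cocharacter $\lambda$ whose weights increase along the decomposition. Merging adjacent summands preserves tightness.

Suppose first that a tight decomposition has semistable summands of decreasing slopes. Then $A$ attains its lower bound $a$ for the cocharacter of this Harder--Narasimhan stratum. Work on an open union of strata in which this one is closed. Theorem~\ref{hl}(2), with $a+1$ in place of $a$, gives a non-zero map $A\to\sigma_*q^*A_1$. By Lemma~\ref{ct} for $\mathbb DA$, the object $A_1$ lies in the limit category of the center. By Theorem~\ref{toda}, $A$ is obtained by $j_!$ from a quasi-compact open set, and the stratum must meet this set. So only finitely many strata occur in this way.

Now take any tight decomposition with decreasing slopes. By Lemma~\ref{ct}, $\CT(A)$ is non-zero at this point of the product $\cZ$ of the moduli stacks of the $F_j$. It also lies in a limit category of $\cZ$. Choose a Harder--Narasimhan type on $\cZ$ which is minimal among those that lie below the type of our point and meet the support of $\CT(A)$. If it is the semistable type, we are in the previous situation.

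Otherwise, on an open set, $\CT(A)$ is non-zero and is supported on this stratum. Its identity is non-zero, so by Theorem~\ref{hl}(2) it attains its lower bound at some point of the center. By the equality in Lemma~\ref{ct}, the corresponding refined decomposition is tight for $A$. Merge adjacent summands so that its polygon is replaced by the concave envelope.

The new polygon is strictly larger than the old one, and it still lies below the Harder--Narasimhan polygon of the original $F$. So this process stops. We reach a tight Harder--Narasimhan decomposition whose polygon lies above the initial one. There are finitely many such polygons, and this gives $c$. \qed

\subsection{Proof of Lemma~\ref{dense}}
By (M3), it suffices to treat tuples of matrices $(x_1,y_1,\dots,x_g,y_g,\xi)$ such that $\sum_e[x_e,y_e]=0$ and $\xi$ commutes with all $x_e$ and $y_e$. Here $g\geq2$. We may assume that $\xi$ is nilpotent, with Jordan blocks of sizes $\lambda_1\geq\dots\geq\lambda_n$.

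Deform $\xi$ to multiplication by $z$ on
\[
\bigoplus_{a=1}^nk[z]/f_a,\qquad f_a=\prod_{j\leq\lambda_a}(z-z_j),
\]
with parameters $(z_j)\in\mathbb A^{\lambda_1}$. For general parameters this is semisimple. The centralizers form a vector bundle over $\mathbb A^{\lambda_1}$. An element $x$ of it has entries $x_{ab}\in k[z]/f_{\max(a,b)}$. The product $x_{ac}y_{cb}$ occurs in $(xy)_{ab}$ with coefficient one whenever $c$ lies between $a$ and $b$.

Embed $k[z]/f_a$ in $k[z]/f_1$ by multiplication by $f_1/f_a$. Then the diagonal entries of a commutator have sum zero. Taking partial sums, the diagonal equations are equivalent to
\[
\sum_e\sum_{a\leq j<b}\frac{f_{j+1}}{f_b}\bigl((x_e)_{ab}(y_e)_{ba}-(y_e)_{ab}(x_e)_{ba}\bigr)=0\quad\text{in }k[z]/f_{j+1},\qquad 1\leq j<n.
\]
We claim that for $z_j=0$, these equations together with the off-diagonal ones form a regular sequence. Granting this, the family of solutions is flat over $\mathbb A^{\lambda_1}$ along the zero fibre, and the lemma follows.

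To prove the claim, set $x_e=y_e=0$ for $e>2$, and pass to initial forms for the following weights. In position $(a,b)$, with $l=b-a$, give $x_1,y_1,x_2,y_2$ the weights
\[
-(2l+2)^2,\qquad-(2l-2)^2,\qquad-(2l+1)^2,\qquad-(2l-1)^2 .
\]
Write $x(l)$ for an entry of $x$ on the $l$-th diagonal. By strict concavity, the heaviest terms of an equation on the diagonal $2l$ are products $x_1(l-1)\,y_1(l+1)$. On the diagonal $2l+1$ they are products $x_2(l)\,y_2(l+1)$.

The $j$-th diagonal equation has one such term, namely $(y_1)_{j,j+1}(x_1)_{j+1,j}$. An off-diagonal equation has two, one for each order of the factors, and their coefficients are $\pm1$. Add to the weight of each matrix a small generic multiple of the row index. This selects the same one of the two terms along a whole diagonal.

Each entry now occurs in at most one initial form. Each initial form is an equation $uv\equiv0\bmod z^\lambda$, where $u$ and $v$ have at least $\lambda$ coefficients. Its solutions have codimension $\lambda$. So the initial forms are a regular sequence, and therefore so are the equations. \qed

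\end{document}
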